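# Ground states of a generic nonlinear Schrödinger equation are asymptotically stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the NLS in $\mathbb R^3$ with a smooth short range potential and a smooth energy subcritical nonlinearity. For a residual set of potentials and nonlinearities, we prove that every ground state satisfying Weinstein's conditions for orbital stability is asymptotically stable in $H^1$, with scattering of the remainder. No frequency is excluded, and no further spectral hypothesis or Fermi golden rule is assumed. We first prove a stability theorem which allows threshold resonances and arbitrary resonances among the internal modes. We then show that its two remaining hypotheses hold, for a generic equation, at all ground states simultaneously.

## 1. Introduction

We study
$$iu_t=-\Delta u+Vu+\beta(|u|^2)u,\qquad u(0)=u_0\in H^1(\mathbb R^3).\tag{1.1}$$
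Orbital stability of its ground states follows from two conditions of Weinstein [W, GSS]. Asymptotic stability requires in addition that the internal modes of the linearization lose their energy to radiation. The mechanism, the nonlinear Fermi golden rule (FGR), was found by Sigal [Si], Buslaev and Perelman [BP], and Soffer and Weinstein [SW].

Cuccagna [Cu1], building on [BC], proved asymptotic stability for any number of internal modes. His hypotheses (H7)–(H11) require constant multiplicities, nonresonance among the eigenvalues and with the threshold, absence of embedded eigenvalues and of threshold singularities, and the FGR. Translations were added in [Cu2, Ba]. Cuccagna and Maeda [CM2] replaced the normal forms by a refined profile and weakened the nonresonance conditions.

These hypotheses have long been expected to be generic [GS, Cu1, CC]. The survey [CM1, §1] records that this was proved only in very special situations, such as the point nonlinearity of [KKS]. For the Klein–Gordon equation near $0$, genericity is in [BC], and degenerate eigenvalues are treated in [LLY]. Embedded eigenvalues of positive signature are unstable under perturbation [CPV], and Kim [K] has recently excluded embedded eigenvalues for pure powers with $V=0$. Threshold resonances have been handled in one dimension, see [L] and its references.

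There is also an obstruction that genericity cannot remove. Ground states come in curves, along which a sum of eigenvalues may cross the threshold, or a new eigenvalue may emerge from it. A transversal crossing survives small changes of the equation. A result on all ground states must therefore treat these resonances.

We prove that, for generic $(V,\beta)$, Weinstein's conditions alone imply asymptotic stability (Theorem 2.1). The dynamical part is Theorem 2.2, which assumes only the FGR and the absence of embedded eigenvalues. Its proof has two main points.

- The threshold component of the solution is treated as one more internal mode, and is estimated in $L^4_t$.
- The solution on $[0,T]$ is written with both the retarded and the advanced Duhamel formula. Their difference is the FGR term, which is then bounded by orbital stability.

For genericity, we make $V$ and $\beta$ oscillate together. This imitates an $x$-dependent change of the nonlinearity and shows that the FGR fails only in infinite codimension.

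Several ideas are borrowed. The refined profile is from [CM2]. Orbital stability or boundedness is used in connection with the FGR in [CMi, KM]. The treatment of the variable phase is in the spirit of [Be], and the double Duhamel argument of §5.5 is that of [T]. The FGR is tested on the highest derivative of the nonlinearity in [BC].

Our genericity concerns the pair $(V,\beta)$. For a prescribed nonlinearity, such as the cubic one, we obtain only Theorem 2.2. We do not decide whether the exceptional set of equations is empty.

## 2. Statement of the main results

Fix $p\in(1,5)$. We use the following hypotheses.

- **(H1)** $\beta\in C^\infty([0,\infty),\mathbb R)$, $\beta(0)=0$, and $|\frac{d^k}{dv^k}\beta(v^2)|\le C_kv^{p-k-1}$ for $v\ge1$, $k\geq 0$.
- **(H2)** $V$ is a real Schwartz function.
- **(H3)** $\omega_*>0$, and $\phi\in H^1$ is a positive solution of $(-\Delta+V+\omega_*+\beta(\phi^2))\phi=0$. The operator $L_+=-\Delta+V+\omega_*+\beta(\phi^2)+2\beta'(\phi^2)\phi^2$ has exactly one negative eigenvalue and trivial kernel.

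Then $\phi$ lies on a smooth curve $\phi_\omega$ of positive solutions. Set $q(\omega)=\|\phi_\omega\|_{L^2}^2$.

- **(H4)** $q'(\omega_*)>0$.
- **(H5)** The linearization $H$ of §3 has no eigenvalue in $(\omega_*,\infty)$.
- **(H6)** The Fermi golden rule stated in §4 holds.

(H3)–(H4) are Weinstein's conditions. We call $\phi$ *asymptotically stable* if there are $\epsilon_0,C>0$ with the following property. If $\epsilon:=\inf_\vartheta\|u_0-e^{i\vartheta}\phi\|_{H^1}<\epsilon_0$, the solution is global, and there are $\theta\in C^1(\mathbb R,\mathbb R)$, $\omega_\pm$ and $h_\pm$ with $|\omega_\pm-\omega_*|+\|h_\pm\|_{H^1}\le C\epsilon$ and
$$\lim_{t\to\pm\infty}\|u(t)-e^{i\theta(t)}\phi_{\omega_\pm}-e^{it\Delta}h_\pm\|_{H^1}=0.\tag{2.1}$$

Let $\mathcal B$ be the Fréchet space of functions satisfying (H1). Its seminorms are the $C^k[0,1]$ norms and the best constants $C_k$. Let $\mathcal V_\infty$ be the Fréchet space of real $V$ with $e^{k|x|}\partial^\alpha V$ bounded for all $k,\alpha$.

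**Theorem 2.1.** *Let $\mathcal V$ be the real Schwartz space or $\mathcal V_\infty$. For all $(V,\beta)$ in a residual subset of $\mathcal V\times\mathcal B$, every $(\omega_*,\phi)$ satisfying (H3)–(H4) is asymptotically stable.*

**Theorem 2.2.** *Under (H1)–(H6), $\phi$ is asymptotically stable. Moreover $u=e^{i\theta}\phi_{\omega(t)}+A+\tilde u$, where $\omega(t)\to\omega_\pm$ and $A(t)\to0$ in the Schwartz space as $t\to\pm\infty$, and $\|\tilde u\|_{L^4_tL^6_x}\le C\epsilon^{1/2}$.*

*If $\omega_*$ is not an eigenvalue or resonance of $H$, nor a sum of its eigenvalues in $(0,\omega_*)$, then also $\|\tilde u\|_{L^a_tW^{1,b}_x}\le C\epsilon$ for all admissible pairs $(a,b)$.*

Thus hypotheses (H7)–(H9) of [Cu1] and the threshold part of its (H10) are removed for every equation. The remaining ones become theorems for a generic equation.

**Notation.** The pairing $\langle f,g\rangle=\int f\cdot g$ is bilinear, and $\sigma_1,\sigma_3$ are the Pauli matrices. We set $\Sigma=\langle x\rangle^{-10}H^1$ and $\Sigma'=\langle x\rangle^{10}H^1$. We write $D=i\partial_t$, so that $m(D)e^{-i\tau t}=m(\tau)e^{-i\tau t}$.

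## 3. Linearization and set up

Call $Y\in\mathbb C^2$ *real* if $\sigma_1\bar Y=Y$. Set
$$\mathbf N(Y)=\beta(Y_1Y_2)\sigma_3Y,\qquad \mathcal E_\omega(Y)=\sigma_3(-\Delta+V+\omega)Y+\mathbf N(Y).$$
Derivatives of $\mathbf N$ at real points are extended to complex multilinear forms. If $(u,\bar u)=e^{i\theta\sigma_3}Y$, then (1.1) reads $iY_t=\mathcal E_\omega(Y)+(\dot\theta-\omega)\sigma_3Y$. The linearization of $\mathcal E_\omega$ at $\Phi_\omega=(\phi_\omega,\phi_\omega)$ is
$$H_\omega=\sigma_3(-\Delta+\omega)+W_\omega,\qquad W_\omega=\sigma_3(V+\beta(\phi_\omega^2))+\beta'(\phi_\omega^2)\phi_\omega^2\begin{pmatrix}1&1\\-1&-1\end{pmatrix}.$$
We drop the subscript when $\omega=\omega_*$. We have $\sigma_1H=-H\sigma_1$ and $H^T=\sigma_3H\sigma_3$.

We use the following consequences of (H1)–(H4), from [W, GSS] and the local theory in [Ca].

- The generalized kernel of $H_\omega$ is spanned by $\sigma_3\Phi_\omega$ and $\partial_\omega\Phi_\omega$.
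- The form $\langle\sigma_3H_\omega f,\bar f\rangle$ is $H^1$-coercive on the complementary spectral subspace. So the spectrum is real, nonzero eigenvalues are semisimple, and $\langle\sigma_3\xi,\bar\xi\rangle>0$ for eigenfunctions with positive eigenvalue.
- For small $\epsilon$ the solution is global, has locally finite $H^1$ Strichartz norms, and stays within $C\epsilon$ of the orbit of $\phi$.

The form of $\sigma_3(H-\omega_*)$ has finite negative index. It is negative on the span of the eigenfunctions with eigenvalue in $(0,\omega_*)$, so this span is finite dimensional. Let $\lambda_1<\dots<\lambda_m$ be these eigenvalues and $E_j$ their complex eigenspaces.

For $|r|<\omega_*$, let $P_r(\omega)$ be the Riesz projection of $H_\omega$ continuing that of $H$ at $r$. It is zero if $r$ is not an eigenvalue. Put $P_d(\omega)=\sum_rP_r(\omega)$.

The only dispersive estimates we need are for the free equation. They are the $L^{b'}\to L^b$ decay estimates, the Strichartz estimates including the endpoint [KT], and $\|e^{is\Delta}\|_{\Sigma\to\Sigma'}\lesssim\langle s\rangle^{-3/2}$. Also, by [A, JK], the operators $(-\Delta-\tau\mp i0)^{-1}:\Sigma\to\Sigma'$ are continuous in $\tau$ and vanish at infinity. They are $C^6$ for $\tau\ne0$, with sixth derivative $O(|\tau|^{-7/2})$ at infinity.

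Set $R_0^\pm(\tau)=(\sigma_3(-\Delta+\omega_*)-\tau\mp i0)^{-1}$. The operators $R_0^\pm(\tau)W$ are compact on $\Sigma'$.

**Lemma 3.1.** *Assume (H5). Then $I+R_0^\pm(\tau)W$ is invertible for $|\tau|>\omega_*$. With $\widetilde W_\omega=W_\omega-iP_d(\omega)$, the operator $I+R_0^\pm(\tau)\widetilde W$ is invertible for all real $\tau\ne\pm\omega_*$.*

*Proof.* Let $y+R_0^\pm(\tau)Wy=0$ with $\tau>\omega_*$. Since $\sigma_3W$ is a real symmetric matrix, $\operatorname{Im}\langle\sigma_3Wy,\bar y\rangle=0$. This says that
$$\widehat{(Wy)_1}(\xi)=0\quad\text{for }|\xi|^2=\tau-\omega_*.\tag{3.1}$$
By Agmon's division theorem [A, §3], (3.1) and $Wy\in\Sigma$ give $y\in L^2$. Hence $y=0$. Negative $\tau$ follow by symmetry.

A null vector for $\widetilde W$ solves $(H-iP_d-\tau)y=0$. Applying $P_d$ gives $P_dy=0$, so $y$ is a null vector for $W$. If $|\tau|<\omega_*$, it is then an eigenfunction killed by $P_d$, hence zero. ∎

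For $\tau>\omega_*$ set $R^\pm=(I+R_0^\pm W)^{-1}R_0^\pm$ and
$$\mathcal D(\tau)=\frac{R^+-R^-}{2\pi i}=(I+R_0^+W)^{-1}\,\frac{R_0^+-R_0^-}{2\pi i}\,(I+WR_0^-)^{-1}.$$
This operator commutes with complex conjugation and has infinite rank. It annihilates $\operatorname{Ran}P_d$, and $(H^T-\tau)\mathcal D(\tau)^T=0$.

Finally, let $\mathcal K=\ker(I+R_0(\omega_*)W)\subset\Sigma'$ be the space of threshold eigenfunctions and resonances. Call $\mathsf F=\sum_{k=1}^{\dim\mathcal K}g_k\langle e_k,\cdot\rangle$, with $g_k,e_k\in C_c^\infty$, *admissible* if $I+R_0(\omega_*)(W+\mathsf F)$ is invertible. Such $\mathsf F$ exist: let the $e_k$ separate $\mathcal K$ and let the $R_0(\omega_*)g_k$ span a complement of the range. Put
$$R^\flat=(I+R_0(\omega_*)(W+\mathsf F))^{-1}R_0(\omega_*).$$
Then $R^\flat\mathsf F$ is the identity on $\mathcal K$ and, by its rank, has range $\mathcal K$.

## 4. The refined profile

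Let $z=(z_1,\dots,z_m)\in E_1\times\dots\times E_m$, and fix bases of real valued eigenfunctions. A monomial of multidegree $\nu$ in $z$ and $\nu'$ in $\bar z$ has *frequency* $\lambda\cdot(\nu-\nu')$ and *weight* $\lambda\cdot(\nu+\nu')$. It is *holomorphic* if $\nu'=0$.

Fix $N\ge2$ with $N\lambda_1>\omega_*$ (take $N=2$ if $m=0$). Let $\rho_0(z)$ be the sum of the moduli of the monomials of weight $>\omega_*$ and degree $\le N$. Let $Z$ be the vector, possibly empty, of holomorphic monomials of weight exactly $\omega_*$. For small $z$,
$$|z|^N+|z||Z|\lesssim\rho_0,\qquad |Z|\lesssim|z|^2.$$
Monomials of degree $>N$ are $O(|z|\rho_0)$. So are nonholomorphic monomials of frequency $\ge\omega_*$, since their holomorphic factor has weight $>\omega_*$.

**Lemma 4.1.** *There are polynomials $\Psi,\tilde\gamma,\tilde\omega,\tilde z$ in $(z,\bar z)$, with coefficients smooth in $\omega$ near $\omega_*$, with the following properties.*

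1. *$\Psi$ is real, has Schwartz coefficients and contains only monomials of weight $\le\omega_*$. Its lowest order part is $\Psi^{(1)}=\sum_j(P_{\lambda_j}(\omega)z_j+\sigma_1\overline{P_{\lambda_j}(\omega)z_j})$.*
2. *The real scalars $\tilde\gamma,\tilde\omega$ are $O(|z|^2)$ and contain only monomials of frequency $0$.*
3. *$\tilde z_j$ contains only monomials of frequency $\lambda_j$. Its linear part at $\omega_*$ is $-i\lambda_jz_j$.*
4. *$Y=\Phi_\omega+\Psi$ satisfies*
$$\mathcal E_\omega(Y)+\tilde\gamma\sigma_3Y-i\tilde\omega\partial_\omega Y-iD_zY\tilde z=L+R,\qquad L=S(\omega)Z-\sigma_1\overline{S(\omega)Z}.\tag{4.1}$$
*Here $P_d(\omega)S(\omega)=0$, and the Taylor series of $R$ contains only monomials of weight $>\omega_*$. In particular $\|R\|_\Sigma\lesssim\rho_0$.*

*Proof.* In degree one, let $i\tilde z_j$ be the action of $H_\omega$ on $\operatorname{Ran}P_{\lambda_j}(\omega)$. Then argue by induction on the degree.

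Consider the monomials with a given degree $\geq2$, a given frequency $r$ and a given weight $\le\omega_*$. The linear part of $i\tilde z$ acts on them by a matrix $\mathbf B(\omega)=r+O(|\omega-\omega_*|)$. The vector of their coefficients on the left of (4.1) has the form
$$H_\omega\psi-\psi\mathbf B(\omega)+v+J.$$
Here $\psi$ collects the new coefficients of $\Psi$, and $J$ is known from lower degrees. The term $v$ comes from the new coefficients of $\tilde\gamma,\tilde\omega,\tilde z$. For $|r|<\omega_*$, it ranges over all vectors with entries in $\operatorname{Ran}P_r(\omega)$.

If $|r|<\omega_*$, take $v=-P_r(\omega)J$ and solve for $\psi$ in $\ker P_r(\omega)$. There the operator is invertible for $\omega$ near $\omega_*$, and elliptic regularity gives Schwartz solutions.

If $|r|=\omega_*$, the monomials are the components of $Z$ or $\bar Z$. Take $v=0$, cancel $P_d(\omega)J$ with $\psi\in\operatorname{Ran}P_d(\omega)$, and put the rest into $L$.

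The solutions are unique, so they respect the reality condition. ∎

At $\omega=\omega_*$, the holomorphic terms of multidegree $\nu$, $|\nu|\ge2$, with $r=\lambda\cdot\nu$, are thus
$$\begin{aligned}&\psi_\nu=-(H-r)^{-1}(1-P_r)J_\nu,&& i\tilde z_\nu=P_rJ_\nu&&(r<\omega_*),\\&\psi_\nu=-(H-r)^{-1}P_dJ_\nu,&& S_\nu=(1-P_d)J_\nu&&(r=\omega_*).\end{aligned}\tag{4.2}$$
The term $J_\nu$ is built from holomorphic terms of lower degree and from $\beta^{(j)}(\phi^2)$, $j\le|\nu|$.

We now regard $a\in E_{m+1}:=\mathcal K$ as one more variable, of frequency and weight $\lambda_{m+1}:=\omega_*$. It is omitted if $\mathcal K=0$. Call $\nu\in\mathbb N_0^{m+1}$ *minimal* if $\lambda\cdot\nu>\omega_*$ and $\lambda\cdot\nu-\lambda_j\le\omega_*$ whenever $\nu_j>0$. The minimal $\nu$ with $\nu_{m+1}>0$ are exactly those of degree two.

Let $\Psi^h$ be the holomorphic part of $\Psi(\omega_*,z)$, and set $\Theta(z)=-R^\flat S(\omega_*)Z$. Let $G_\nu(z,a)$ be the part of multidegree $\nu$ in the Taylor series of
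$$\mathbf N(\Phi+\Psi^h(z)+\Theta(z)+a).$$

- **(H6)** For some admissible $\mathsf F$ the following holds. For all nonzero $z_1,\dots,z_m,a$ and every $r$, the vectors $\mathcal D(r)G_\nu(z,a)$, with $\nu$ minimal and $\lambda\cdot\nu=r$, are linearly independent.

By homogeneity and compactness, (H6) implies, for small $(z,a)$,
$$\sum_r\Big\|\mathcal D(r)\sum_{\nu\text{ minimal},\ \lambda\cdot\nu=r}G_\nu(z,a)\Big\|_{\Sigma'}\gtrsim\rho_0(z)+|z||a|+|a|^2.\tag{4.3}$$

## 5. Dispersion

We prove Theorem 2.2. By time reversal it suffices to consider $t\ge0$.

### 5.1. Modulation

Orbital stability and the implicit function theorem give $C^1$ functions $\theta,\omega,z$ with
$$(u,\bar u)=e^{i\theta\sigma_3}(Y(\omega,z)+f),\qquad P_d(\omega)f=0,\qquad|\omega-\omega_*|+|z|+\|f\|_{H^1}\lesssim\epsilon.$$
With $\gamma=\dot\theta-\omega$, we obtain from (4.1)
$$if_t=\sigma_3(-\Delta+\dot\theta)f+W_\omega f+L+F+\mathcal C,\qquad F=R+\mathcal M+\mathcal Q,\tag{5.1}$$
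where
$$\begin{aligned}\mathcal M&=(\gamma-\tilde\gamma)\sigma_3Y-i(\dot\omega-\tilde\omega)\partial_\omega Y-iD_zY(\dot z-\tilde z),\\ \mathcal Q&=(\mathbf N'(Y)-\mathbf N'(\Phi_\omega))f+\tfrac12\mathbf N''(Y)(f,f).\end{aligned}$$
The Taylor remainder $\mathcal C$ satisfies $|\mathcal C|+|\nabla\mathcal C|\lesssim(|f|^2+|f|^4)(|f|+|\nabla f|)$. Set
$$\ell=\|f\|_{\Sigma'},\qquad\rho=\rho_0(z)+|z|\ell+\ell^2.$$
Apply $P_d(\omega)$ to (5.1), using $P_d(\omega)L=0$ and $P_d(\omega)f_t=-\dot\omega(\partial_\omega P_d)f$. This gives
$$|\gamma-\tilde\gamma|+|\dot\omega-\tilde\omega|+|\dot z-\tilde z|+\|F\|_{W^{1,6/5}}\lesssim\rho,\qquad \mu:=|\gamma|+|\dot\omega|\lesssim|z|^2+\rho.\tag{5.2}$$

Let $M$ be a monomial of degree $\ge2$ and frequency $r$. By Lemma 4.1(3) and (5.2), $DM$ equals $O(\epsilon\rho)$ plus a combination of monomials of frequency $r$, whose degree and weight are at least those of $M$. At $\omega=\omega_*$ the only term of the same degree is $rM$. Let $\mathbf M_r$ be the vector of the monomials of frequency $r$, weight $>\omega_*$ and degree $\le N$. It follows that
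$$DZ=B(\omega)Z+O(\epsilon\rho),\qquad D\mathbf M_r=(r+\mathcal N_r)\mathbf M_r+O(\epsilon\rho),\tag{5.3}$$
where $B$ is smooth and the matrices $B(\omega_*)-\omega_*$ and $\mathcal N_r$ are nilpotent.

**Proposition 5.1.** *For small $\epsilon$, $\|\rho\|_{L^2(0,\infty)}\lesssim\epsilon$.*

Fix $T$ and put $X=\epsilon+\|\rho\|_{L^2(0,T)}$. By continuity in $T$, it suffices to show that $X\le1$ implies $X\lesssim\epsilon$. Constants are independent of $T$ and $\epsilon$. The symbol $o(1)$ denotes a quantity tending to $0$ with $\epsilon$, uniformly in $T$.

We extend $z,f$ and the source terms by zero outside $[0,T]$. We extend $\omega$ continuously by constants, and $\theta$ by $\dot\theta=\omega$.

### 5.2. Preliminary estimates

**Lemma 5.2.** *We have $\Upsilon:=\|f\|_{L^4L^6}^2+\|f\|_{L^8L^{12}}^4\lesssim X$ and $\|\mathcal C\|_{L^2W^{1,6/5}}\lesssim\epsilon X$.*

*Proof.* Hölder's inequality gives $\|\mathcal C\|_{L^2W^{1,6/5}}\lesssim\epsilon\Upsilon$. In the free Duhamel formula for (5.1), the datum and the sources $F,\mathcal C$ contribute $O(X+\epsilon\Upsilon)$ to the Strichartz norms. These control $L^4L^6$ and $L^8L^{12}$.

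The remaining source has size $g=\|W_\omega f+L\|_\Sigma\lesssim\ell+|Z|$. So $\|g\|_{L^4}^2\lesssim X$ and $\|g\|_{L^8}^4\lesssim X$.

The norm $\|e^{is\Delta}\|_{\Sigma\to L^{12}}\lesssim\min(|s|^{-1/4},|s|^{-5/4})$ is integrable. This settles $L^8L^{12}$.

For $L^4L^6$, time lags $s\le1$ are handled by $H^1\subset L^6$. For lags $2^j\le s\le2^{j+1}$, let $g_j(t)$ be the quadratic mean of $g(t-s)$ over this range. This part of the Duhamel integral is $O(2^{j/2}g_j)$ in $L^2_x$, by the endpoint Strichartz estimate, and $O(2^{-j/2}g_j)$ in $L^\infty_x$. Hence it is $O(2^{-j/6}g_j)$ in $L^6_x$. Since $\|g_j\|_{L^4}\le\|g\|_{L^4}$, we can sum over $j$.

Therefore $\Upsilon\lesssim X+(X+\epsilon\Upsilon)^2+(X+\epsilon\Upsilon)^4$. Continuity in the final time concludes the proof. ∎

For a function $g$ of $t\in\mathbb R$ with values in a Banach space, define
$$[g]=\big\||z|\,\|g\|\big\|_{L^2_t}+X^{1/2}\|g\|_{L^4_t}.$$
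Call $g$ *tame* if $[g]\lesssim X$ and $\|g\|_{L^\infty_t}\lesssim\epsilon$. Both $f$, with values in $\Sigma'$, and $Z$ are tame. By interpolation,
$$\|g\|_{L^2_t}\lesssim X,\quad\|g\|_{L^\infty_t}\lesssim\epsilon\quad\Longrightarrow\quad[g]\lesssim\epsilon^{1/2}X.\tag{5.4}$$

**Lemma 5.3.** *With $\alpha=\frac{N-2}{2N-2}<\frac12$, we have $[g(\cdot-s)]\lesssim\langle s\rangle^\alpha[g]$.*

*Proof.* Let $Q=\int|u|^2$ and $E=\int|\nabla u|^2+V|u|^2+\int_0^{|u|^2}\beta$. Define $e$ by $e(q(\omega))=E(\phi_\omega)$, so that $e'=-\omega$. The functional $\mathbf E=E-e(Q)$ is conserved and gauge invariant. It vanishes with its gradient at each $\phi_\omega$. By coercivity, $n:=\mathbf E(Y)^{1/2}\approx|z|$.

We have $i\partial_tY=\mathcal E_\omega(Y)+\gamma\sigma_3Y-(L+R+\mathcal M)$. The first two terms do not change $\mathbf E$. The terms $R+\mathcal M$ contribute $O(|z|\rho)$ to $\frac d{dt}n^2$. Since $P_d(\omega)L=0$, the Hessian of $\mathbf E$ at $\Phi_\omega$ vanishes on $(\Psi^{(1)},iL)$. So $L$ contributes $O(|z|^2|Z|)=O(|z|\rho)$.

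Thus $|\dot n|\lesssim\rho$ on $(0,T)$. Including the two jumps, which are $O(\epsilon)$,
$$\|n(\cdot+s)-n\|_{L^2}\lesssim\langle s\rangle X,\qquad\|n(\cdot+s)-n\|_{L^{2N}}\lesssim X^{1/N}.$$
Interpolation gives $\|n(\cdot+s)-n\|_{L^4}\lesssim\langle s\rangle^\alpha X^{1/2}$. The lemma follows by Hölder's inequality. ∎

In particular, integral operators in $t$ with kernel $O(\langle t-t'\rangle^{-3/2})$ preserve tameness.

Call an operator *elementary* if it is of one of the following types, possibly operator valued:

- convolution in $t$ with a kernel $O(\langle s\rangle^{-6})$;
- such a convolution conjugated by $e^{\pm i\theta(t)}$;
- multiplication by a smooth function of $\omega(t)$.

Its frozen version $A^{[\omega]}$ is the Fourier multiplier obtained by replacing $\omega(t)$ with the constant $\omega$ and $\theta(t)$ with $\omega t$.

**Lemma 5.4.** *If $g$ is tame and $A_1,A_2$ are elementary, then*
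$$A_1A_2g(t)-\big(A_1^{[\omega]}A_2^{[\omega]}g\big)(t)\big|_{\omega=\omega(t)}=O(\epsilon X)\quad\text{in }L^2_t.$$

*Proof.* For $|s|\le\varsigma$,
$$|\omega(t-s)-\omega(t)|+|\theta(t)-\theta(t-s)-s\omega(t)|\lesssim\langle\varsigma\rangle\int_{-\varsigma}^{\varsigma}\mu(t+s')\,ds'.$$
By (5.2) and Lemma 5.3, $\|\mu(\cdot+s)g\|_{L^2_t}\lesssim\langle s\rangle^\alpha\epsilon X$. So lags $s_1,s_2$ contribute $O(\langle|s_1|+|s_2|\rangle^{2+\alpha}\epsilon X)$. This is integrable against the two kernels. ∎

### 5.3. Separation of the threshold frequencies

Let $U(t,t')=\exp\big(-i\sigma_3[-(t-t')\Delta+\theta(t)-\theta(t')]\big)$, and set
$$K^\pm g(t)=i\int_{\mp\infty}^tU(t,t')g(t')\,dt'.$$
For $\theta=\omega_*t$ this is $R_0^\pm(D)$. In general, as a map from $\Sigma$ to $\Sigma'$,
$$\text{the kernel of }K^\pm-R_0^\pm(D)\text{ is }O\big(\langle s\rangle^{-3/2}\min(1,\epsilon|s|)\big),\qquad s=t-t'.\tag{5.5}$$
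So this difference has norm $O(\epsilon^{1/2})$ on $L^2_t$, and norm $O(\epsilon^{1/2-\alpha})$ for $[\,\cdot\,]$.

Since the extended $f$ has compact support in time, (5.1) gives, for both signs,
$$f+K^\pm(W_\omega f+L+F)=f^\pm,\qquad\|f^\pm\|_{L^2\Sigma'}\lesssim\epsilon.\tag{5.6}$$
Here $f^\pm$ consists of $-K^\pm\mathcal C$ and of the free waves issued from $f(0)$ and $f(T)$. Its bound follows from the Strichartz estimates, Lemma 5.2 and orbital stability. Also $\|K^\pm F\|_{L^2\Sigma'}\lesssim X$.

Fix an even smooth $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $0<\delta<\omega_*/4$ put
$$\chi_\delta^\pm=\chi((D\mp\omega_*)/\delta),\qquad\Pi_\delta=1-\chi^+_\delta-\chi^-_\delta.$$

**Lemma 5.5.** *For fixed $\delta$ and small $\epsilon$,*
$$\|(1-\chi_\delta^+)Z\|_{L^2}\le C_\delta\epsilon X,\qquad\|\Pi_\delta f\|_{L^2\Sigma'}\le C_\delta X,\tag{5.7}$$
$$(I+R_0^\pm(D)W)\Pi_\delta f=\Pi_\delta(f^\pm-K^\pm F)+O(C_\delta\epsilon^{1/2}X)\quad\text{in }L^2\Sigma'.\tag{5.8}$$

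*Proof.* On $\mathbb R$, (5.3) holds with additional Dirac masses of size $O(\epsilon^2)$ at $0$ and $T$. Apply $1-\chi^+_\delta$ and commute it with $B(\omega)$ by Lemma 5.4. On the support of $1-\chi^+_\delta$, the matrix $(\tau-B(\omega_*))^{-1}$ is bounded and square integrable. Absorbing $B(\omega)-B(\omega_*)=O(\epsilon)$ gives the first bound in (5.7). By Lemma 5.4 again, $\Pi_\delta L=O(C_\delta\epsilon X)$ in $L^2\Sigma$.

We claim that, for tame $g$ with values in $\Sigma$,
$$\|(\Pi_\delta K^\pm-K^\pm\Pi_\delta)g\|_{L^2\Sigma'}\le C_\delta\epsilon X.\tag{5.9}$$
On the first component, $K^\pm=e^{-i\theta}(-\Delta-D\mp i0)^{-1}e^{i\theta}$. The second component is symmetric. Put $\chi_\theta=e^{-i\theta}\chi(4D/\delta)e^{i\theta}$, which commutes with $K^\pm$.

The operator $K^\pm(1-\chi_\theta)$ is elementary. Indeed its kernel is bounded, and before conjugation its symbol has an integrable sixth derivative. By Lemma 5.4 it commutes with $\Pi_\delta$ up to the allowed error.

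The remaining terms are $(\Pi_\delta\chi_\theta)K^\pm g$ and $K^\pm(\chi_\theta\Pi_\delta)g$. The frozen symbols of $\Pi_\delta$ and $\chi_\theta$ have disjoint supports, and $K^\pm g$ is tame. Lemma 5.4 therefore bounds both terms, which proves (5.9).

Apply $\Pi_\delta$ to (5.6), noting that $W_\omega f=\widetilde W_\omega f$. By (5.9) and Lemma 5.4,
$$\Pi_\delta f+K^\pm W_\omega\Pi_\delta f=\Pi_\delta(f^\pm-K^\pm F)+O(C_\delta\epsilon X),$$
and the same holds with $\widetilde W_\omega$. By (5.5), freezing the coefficients at $\omega_*$ costs $O(\epsilon^{1/2}\|\Pi_\delta f\|_{L^2\Sigma'})$. By Lemma 3.1, $(I+R_0^\pm(\tau)\widetilde W)^{-1}$ is bounded on the support of $\Pi_\delta$. Plancherel's theorem gives the second bound in (5.7). The version with $W_\omega$ then gives (5.8). ∎

Fix $\delta_0$ so small that $\Pi_{\delta_0}=1$ near $\lambda\cdot\nu$ for all minimal $\nu$. Set
$$f_+=\chi^+_{\delta_0}f,\qquad a=R^\flat\mathsf Ff_+\in\mathcal K.$$
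Both functions are tame.

**Lemma 5.6.** *We have $[(D-\omega_*)a]=o(1)X$, and*
$$f=a+\Theta(z)+\sigma_1\overline{(a+\Theta(z))}+f^\flat,\qquad[f^\flat]=o(1)X\quad\text{in }\Sigma'.\tag{5.10}$$

*Proof.* Let $m(D)$ have kernel $O(\langle s\rangle^{-3/2})$, and let $g$ be $f_+$ or $Z$. We first show that
$$[(m(D)-m(\omega_*))g]=o(1)X.\tag{5.11}$$
By (5.7), applied with $\delta/2$, and (5.4), we have $[(1-\chi_\delta^+)g]\le C_\delta\epsilon^{1/2}X$. The kernel of $(m(D)-m(\omega_*))\chi_\delta^+$ has $L^1(\langle s\rangle^\alpha ds)$ norm at most
$$C\int\langle s\rangle^{-3/2}\min(\delta^{1-\alpha}|s|,|s|^\alpha)\,ds\lesssim\delta^{1/2-\alpha}.$$
Apply Lemma 5.3, and let first $\epsilon$ and then $\delta$ tend to $0$. This proves (5.11). The first assertion follows by taking $m\in C_c^\infty$ equal to $\tau-\omega_*$ on the support of $\chi^+_{\delta_0}$.

The function $f^+-K^+F$ is $O(X)$ in $L^2\Sigma'$. By (5.6) it is also $O(\epsilon)$ in $L^\infty\Sigma'$. So (5.4)–(5.6) give
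$$\big[f+R_0^+(D)(Wf+L|_{\omega=\omega_*})\big]=o(1)X.$$
Apply $\chi^+_{\delta_0}$ and use (5.7) and (5.11). We obtain
$$\big[f_++R_0(\omega_*)(Wf_++S(\omega_*)Z)\big]=o(1)X.$$
Applying $(I+R_0(\omega_*)(W+\mathsf F))^{-1}$ gives $[f_+-a-\Theta(z)]=o(1)X$.

Finally, $f=f_++\sigma_1\overline{f_+}+\Pi_{\delta_0}f$, and $[\Pi_{\delta_0}f]=o(1)X$ by (5.7) and (5.4). ∎

### 5.4. The Fermi golden rule

Insert (5.10) into $\mathcal Q$, expand $R$ to degree $N$, and freeze the coefficients at $\omega_*$. Products of two $\Sigma'$ functions with a Schwartz function lie in $W^{1,6/5}$. So the terms containing $f^\flat$ are $O([f^\flat])$ in $L^2W^{1,6/5}$. We get
$$F=G+F^d+F',\qquad\|G\|_{L^2\Sigma}+\|F^d\|_{L^2\Sigma}\lesssim X,\qquad\|F'\|_{L^2W^{1,6/5}}=o(1)X.$$
Here $F^d$ is the leading part of $\mathcal M$ and takes values in $\operatorname{Ran}P_d(\omega_*)$. The term $G$ is a polynomial in $z,\bar z,a,\bar a$ with constant coefficients in $\Sigma$. Its monomials have weight $>\omega_*$ and degree $\le N$, and those containing $a$ or $\bar a$ are quadratic.

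Consider the part of $G$ of frequency $r>\omega_*$. Its nonholomorphic and nonminimal terms are $O(\epsilon X)$ in $L^2\Sigma$. By Lemma 4.1(1)–(3), only $\mathbf N(Y)$ contributes holomorphic terms to $R$. Hence the minimal terms are exactly the $G_\nu(z,a)$ with $\lambda\cdot\nu=r$.

Let $M$ be a monomial of $G$ of frequency $r'$, and let $m$ be bounded and continuous at $r'$. We claim that
$$\|(m(D)-m(r'))M\|_{L^2}=o(1)X.\tag{5.12}$$
Indeed, $M$ is a component of a vector $\mathbf M$ with $\|\mathbf M\|_{L^2}\lesssim X$ and
$$(D-r'-\mathcal N)\mathbf M=o(1)X\ \text{in }L^2,\quad\text{up to Dirac masses }O(\epsilon^2),$$
where $\mathcal N$ is nilpotent. Without $a,\bar a$, this is (5.3). With them, it follows from (5.2) and Lemma 5.6, with $\mathcal N=0$. So the part of $\mathbf M$ with frequencies outside any fixed neighborhood of $r'$ is $o(1)X$. Inside the neighborhood we use the continuity of $m$. This proves (5.12).

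Now let $r=\lambda\cdot\nu$ with $\nu$ minimal. Take $\vartheta\in C_c^\infty(\omega_*,\infty)$ with $\vartheta(r)=1$, supported where $\Pi_{\delta_0}=1$ and away from the other frequencies of $G$. Apply $\vartheta(D)(I+R_0^\pm(D)W)^{-1}$ to (5.8). By (5.5) and (5.6),
$$\vartheta(D)f=-\vartheta(D)R^\pm(D)(G+F^d)+O(\epsilon)+o(1)X\quad\text{in }L^2\Sigma'.$$
Subtract the two identities. Since $\mathcal D(\tau)P_d=0$,
$$\|\vartheta(D)\mathcal D(D)G\|_{L^2\Sigma'}\lesssim\epsilon+o(1)X.$$
Using (5.12), summing over $r$ and applying (4.3), we find
$$\big\|\rho_0+|z||a|+|a|^2\big\|_{L^2}\lesssim\epsilon+o(1)X.$$
By (5.10), $\ell\lesssim|a|+|Z|+\|f^\flat\|_{\Sigma'}$. So the same bound holds for $\|\rho\|_{L^2}$. Thus $X\lesssim\epsilon+o(1)X$, and Proposition 5.1 is proved. ∎

### 5.5. Scattering

We now work on $[0,\infty)$. Lemma 5.2 gives $\|f\|_{L^4L^6}\lesssim\epsilon^{1/2}$. Both $z$ and $f$ are uniformly continuous in $t$, the latter in $L^b$ for $2\le b<6$. Hence $z(t)\to0$, and $f(t)\to0$ in $L^b$ for $2<b<6$.

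The function $v=e^{i\theta}f_1$ is bounded in $H^1$ and solves $iv_t+\Delta v=F_1+F_2$. Here $g=\|F_1\|_\Sigma\in L^4(0,\infty)$ and $F_2\in L^2W^{1,6/5}$. The part of $v$ due to the datum and to $F_2$ scatters in $H^1$.

The other part, $v_1(t)=-i\int_0^te^{i(t-s)\Delta}F_1(s)\,ds$, is therefore bounded in $H^1$. Testing against Schwartz functions shows that $e^{-it\Delta}v_1(t)$ has a weak limit $h$. Put
$$w(t)=v_1(t)-e^{it\Delta}h=i\int_t^\infty e^{i(t-s')\Delta}F_1(s')\,ds',$$
where the integral converges weakly. Since $e^{-it\Delta}w(t)\rightharpoonup0$, pairing $w$ with $v_1$ in $H^1$ gives
$$\|w(t)\|_{H^1}^2\lesssim o_{t\to\infty}(1)+\int_0^t\!\!\int_t^\infty\langle s'-s\rangle^{-3/2}g(s)g(s')\,ds'\,ds.$$
Average over $t\in[T,2T]$. The region $s'\le3T$ contributes $O(T^{-1/2}\|g\|^2_{L^2(0,3T)})$. The region $s'>3T$ contributes $O(\|g\|_{L^4}\|g\|_{L^4(3T,\infty)})$. Both tend to $0$ because $g\in L^4$. So $w(t_n)\to0$ in $H^1$ along some sequence $t_n\to\infty$.

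We have $u=e^{i\theta}\phi_{\omega(t)}+e^{it\Delta}h_++w+o(1)$ in $H^1$, with $\|h_+\|_{H^1}\lesssim\epsilon$; here and below $o(1)$ refers to $t\to\infty$. The convergences just proved give
$$\begin{aligned}Q(u)-\|h_+\|_2^2&=q(\omega(t))+\|w\|_2^2+o(1),\\E(u)-\|\nabla h_+\|_2^2&=e(q(\omega(t)))+\|\nabla w\|_2^2+o(1).\end{aligned}$$
Since $e'=-\omega$, the constant $E(u)-\|\nabla h_+\|_2^2-e(Q(u)-\|h_+\|_2^2)$ equals
$$\|\nabla w\|_2^2+(\omega_*+O(\epsilon))\|w\|_2^2+o(1).$$
Evaluation along $t_n$ shows that the constant is zero. Hence $w(t)\to0$ in $H^1$. Then $q(\omega(t))$ converges, so $\omega(t)$ converges, and (2.1) follows. We take $A=e^{i\theta}\Psi_1$ and $\tilde u=v$.

Suppose finally that $\mathcal K=0$ and $Z$ is empty. Then $L=0$, and $I+R_0^+(\tau)\widetilde W$ is invertible for all real $\tau$. So (5.5) and (5.6) give $\|\ell\|_{L^2}\lesssim\epsilon$, and the Strichartz bounds follow from (5.1). This completes the proof of Theorem 2.2. ∎

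## 6. Genericity

We show that, for a residual set of $(V,\beta)$, (H3)–(H4) imply (H5)–(H6). We take $\mathcal V=\mathcal V_\infty$ until the last step, and write $\omega$ for $\omega_*$.

It suffices to consider ground states with $\phi^2<M$, for each $M\in\mathbb N$. Only $\beta|_{[0,M]}$ then matters. The restriction map is continuous and open, so preimages of meagre sets are meagre. We may therefore let $\mathfrak p=(V,\beta)$ range in the separable Fréchet space
$$\mathcal P=\mathcal V\times\{\beta\in C^\infty[0,M]:\beta(0)=0\}.$$

By the implicit function theorem, the triples $(\mathfrak p,\omega,\phi)$ satisfying (H3)–(H4) are covered by countably many charts on which $\phi$ is a smooth function of $(\mathfrak p,\omega)$. We fix one chart. Locally in the parameters, $\phi$ and its parameter derivatives are $O(e^{-c|x|})$ for every $c<\sqrt\omega$. Hence $W=O(e^{-2c|x|})$.

### 6.1. Two transversality lemmas

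Call $\mathcal Z\subset\mathcal P\times\mathbb R^k$ *thin* if its projection to $\mathcal P$ is meagre. By separability this is a local property.

**Lemma 6.1.** *Suppose that, near a point $(\mathfrak p_0,w_0)$, the set $\mathcal Z$ lies in the zero set of a $C^3$ map $\mathcal F$ into $\mathbb R^n$, with $n>k$. Assume one of the following at this point:*

*(a) $D_{\mathfrak p}\mathcal F$ is onto;*

*(b) $D^2_{\mathfrak p}(\mathbf b\cdot\mathcal F)$ has infinite rank for every $\mathbf b\in\mathbb R^n\setminus0$.*

*Then $\mathcal Z$ is thin near the point.*

*Proof.* (a) Choose an $n$-dimensional subspace $\mathcal P_0$ on which $D_{\mathfrak p}\mathcal F$ is invertible. Restrict to a small closed neighborhood, compact in $w$. The projection of the zero set is then closed. It meets each translate of $\mathcal P_0$ in a subset of a $C^1$ image of a $k$-manifold, which is a null set. So it is nowhere dense.

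(b) On a neighborhood, the Hessians have rank at least $n'=k+n+1$ for all unit $\mathbf b$. Where $D_{\mathfrak p}\mathcal F$ is onto, use (a). Elsewhere, $D_{\mathfrak p}(\mathbf b\cdot\mathcal F)=0$ for some unit $\mathbf b$. Apply (a) in the variables $(\mathfrak p,w,\mathbf b)$ to $n'$ suitable directional derivatives of $\mathbf b\cdot\mathcal F$. ∎

For $\varphi\in C_c^\infty$, the variation $\delta V=-\phi^{-1}L_+\varphi$ produces $\delta\phi=\varphi$.

**Lemma 6.2.** *Let $\mathcal F$ be a real function such that, for $b\in C_c^\infty(0,M)$,*
$$D_\beta\mathcal F[b]=\sum_{j=0}^n\int b^{(j)}(\phi^2)\,\Gamma_j\,dx.\tag{6.1}$$
*Assume that, for each compact $K$ and $\varphi$ supported in $K$, the above variation of $V$ gives $\|\delta\Gamma_j\|_{L^1(K)}\le C_K\|\varphi\|_{L^2}$. If $\Gamma_n$ is continuous and nonzero on an unbounded set, then $D_{\mathfrak p}^2\mathcal F$ has infinite rank.*

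*Proof.* The mixed second derivative is
$$\sum_j\int\big(2\phi\varphi\,b^{(j+1)}(\phi^2)\Gamma_j+b^{(j)}(\phi^2)\,\delta\Gamma_j\big)\,dx.$$
Complexify, and take $b(s)=k^{-n-1}e^{iks}b_0(s)$ and $\varphi=e^{-ik\phi^2}\varphi_0$. As $k\to\infty$ the expression tends to
$$2i^{n+1}\int\phi\,\varphi_0\,b_0(\phi^2)\,\Gamma_n\,dx.$$
Since $0<\phi\to0$ at infinity, $\phi$ takes infinitely many values on $\{\Gamma_n\ne0\}$. So the limiting form in $(b_0,\varphi_0)$ has infinite rank. A limit of forms of bounded rank has finite rank, which proves the lemma. ∎

The functions $\mathcal F$ used below are built from $\phi$, from $\beta^{(j)}(\phi^2)$ with $j\le n$, and from fixed smooth functions. The construction uses finitely many products, pairings, smooth operations on scalars, and resolvents of $H$ or $H+\mathsf F$. Contour integrals of resolvents are allowed.

The chain rule and transposition then give (6.1). Each $\Gamma_j$ is built in the same way, using also $L_+^{-1}$, transposes and $\tau$-derivatives of resolvents, and $\beta^{(n+1)}$. The variation $\delta\phi=-L_+^{-1}(b(\phi^2)\phi)$ contributes only to $\Gamma_0$.

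The bound on $\delta\Gamma_j$ also holds. Indeed, $\delta V$ and $\delta W$ are supported in $K$ and are $O(\|\varphi\|_{L^2})$ in $H^{-2}$. They enter $\delta\Gamma_j$ only multiplied by smooth functions and under a resolvent, which restores two derivatives. By induction on the construction, each factor of $\Gamma_j$ varies by $O(\|\varphi\|_{L^2})$ in a weighted $L^2$ space. So only the condition on $\Gamma_n$ has to be checked.

We write $y^\sigma=y_1+y_2$. If $Hy=\tau y$ with $\tau\ne0$, then $L_+y^\sigma=\tau(y_1-y_2)$. Unique continuation for $|\Delta y|\le C|y|$ gives
$$y\not\equiv0\quad\Longrightarrow\quad y^\sigma\ne0\text{ on a dense open set.}\tag{6.2}$$

### 6.2. Solutions without a far field

For $\tau>0$ put $\kappa=|\omega-\tau|^{1/2}$. Let $\mathcal H_\tau$ be the real span of the following functions, where $|\mathbf e|=1$:

- $e^{\kappa\mathbf e\cdot x}$, if $\tau<\omega$;
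- the harmonic polynomials, if $\tau=\omega$;
- $\cos(\kappa\mathbf e\cdot x)$ and $\sin(\kappa\mathbf e\cdot x)$, if $\tau>\omega$.

No nonzero element of $\mathcal H_\tau$ tends to $0$ at infinity.

Call a solution $\zeta\ne0$ of $\zeta+R_0^+(\tau)W\zeta=0$ *silent* if $\langle\eta,(W\zeta)_1\rangle=0$ for all $\eta\in\mathcal H_\tau$. By (3.1), every solution with $\tau>\omega$ is silent. In particular embedded eigenfunctions are silent. The conjugate of a silent solution is silent, so if one exists, a real valued one exists.

**Lemma 6.3.** *The set of $(\mathfrak p,\omega)$ admitting a silent solution is thin.*

*Proof.* Let $\zeta$ be real valued and silent. As in §3, choose a finite rank $\mathsf F$, from a fixed countable dense family, such that $R^\flat=(I+R_0^+(\tau)(W+\mathsf F))^{-1}R_0^+(\tau)$ exists. Then $\zeta=R^\flat g$ with $g=\mathsf F\zeta$.

Use the variables $w=(\omega,\tau,g)$, $g\in\operatorname{Ran}\mathsf F$, if $\tau\ne\omega$. Treat the case $\tau=\omega$ separately, with $w=(\omega,g)$. Take more than $\dim w$ independent elements $\eta_i\in\mathcal H_\tau$, depending smoothly on $w$. The functions
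$$\mathcal F_i=\operatorname{Re}\big\langle(\eta_i,0),(W+\mathsf F)R^\flat g-g\big\rangle$$
vanish at silent solutions.

For $\eta=\sum b_i\eta_i\ne0$, the variation of $\mathbf b\cdot\mathcal F$ is $\operatorname{Re}\langle\psi,\delta W\zeta\rangle$, where
$$\psi=(\eta,0)-(R^\flat)^T(W+\mathsf F)^T(\eta,0)=(\eta,0)+o(1)\quad\text{as }|x|\to\infty.$$
So (6.1) holds with $n=1$ and $\Gamma_1=\phi^2\zeta^\sigma\operatorname{Re}(\psi_1-\psi_2)$. By (6.2), $\Gamma_1$ is nonzero on an unbounded set. Lemmas 6.2 and 6.1(b) conclude the proof. ∎

From now on we consider only points without silent solutions. There (H5) holds. Put $\kappa_j=\sqrt{\omega-\lambda_j}$ for $j\le m+1$. Every $\zeta\in E_j\setminus0$ satisfies
$$\zeta^\sigma(x)=|x|^{-1-l}e^{-\kappa_j|x|}\big(A_\zeta(x/|x|)+o(1)\big),\tag{6.3}$$
where $A_\zeta\not\equiv0$ is real analytic on the sphere, and $l=0$ if $j\le m$.

To see this, note that $\zeta_2=O(e^{-\sqrt\omega|x|})$ and
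$$\zeta_1=-\frac{e^{-\kappa_j|x|}}{4\pi|x|}*(W\zeta)_1.$$
For $j\le m$ this gives $A_\zeta(\mathbf e)=-\frac1{4\pi}\langle e^{\kappa_j\mathbf e\cdot x},(W\zeta)_1\rangle$. For $j=m+1$, $A_\zeta$ is the first nonzero multipole.

### 6.3. Double resonances

The *type* of $(\mathfrak p,\omega)$ consists of the least allowed $N$, the dimensions of $E_1,\dots,E_{m+1}$, and the signs of $\lambda\cdot(\nu-\nu')$ for $\nu,\nu'\in\mathbb N_0^{m+1}$ of degree $\le N$. There are countably many types.

Near a given point, the Riesz projections and the means $\bar\lambda_j=\operatorname{tr}(HP_{\lambda_j})/\dim E_j$, $j\le m$, extend smoothly in $(\mathfrak p,\omega)$. At nearby points of the same type, the $\bar\lambda_j$ are the eigenvalues $\lambda_j$.

**Lemma 6.4.** *The set of points where $\sum_{j\le m}d_j\lambda_j=\sum_{j\le m}d_j\kappa_j=0$ for some $d\in\mathbb Z^m\setminus0$ is thin.*

*Proof.* Fix $d$ and a type. Let $\xi_{ji}$ be a real valued basis of $E_j$ with $\langle\sigma_3\xi_{ji},\xi_{jk}\rangle=\delta_{ik}$. First order perturbation theory, with $\delta\phi=-L_+^{-1}(\phi\,\delta V)$, gives $D_V\bar\lambda_j[\delta V]=\int k_j\,\delta V$, where
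$$k_j=\frac1{\dim E_j}\sum_i|\xi_{ji}|^2+O(e^{-2c|x|})\quad\text{for all }c<\sqrt\omega.$$
By (6.3), the $k_j$ have distinct exact decay rates $2\kappa_j<2\sqrt\omega$. So they are linearly independent, and $D_{\mathfrak p}(\bar\lambda_1,\dots,\bar\lambda_m)$ is onto.

Since $\sum d_j\lambda_j=0$, at least two $d_j$ are nonzero. So the vectors $(d_j)$ and $(d_j/\kappa_j)$ are independent. Apply Lemma 6.1(a) with $w=\omega$ and $\mathcal F=\big(\sum d_j\bar\lambda_j,\sum d_j\sqrt{\omega-\bar\lambda_j}\big)$. ∎

### 6.4. Proof of Theorem 2.1

Discard the thin sets of Lemmas 6.3 and 6.4. Fix a type, and fix $\mathsf F$ in a countable dense family. Every point has an admissible $\mathsf F$ in such a family.

Suppose that the independence in (H6) fails at a point where $\mathsf F$ is admissible. Write $(\zeta_1,\dots,\zeta_{m+1})=(z,a)$. For some $r$, some nonzero $\zeta_j$ and some $c\ne0$,
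$$\mathcal D(r)\sum_\nu c_\nu G_\nu(\zeta)=0,\tag{6.4}$$
where the sum is over the minimal $\nu$ with $\lambda\cdot\nu=r$.

Use $w=(\omega,\zeta,c)$ as additional variables. Here $\zeta_j$ is parametrized by the Riesz projection for $j\le m$, and $a$ by $R^\flat g$ with $g\in\operatorname{Ran}\mathsf F$. In (4.2) and (6.4), replace $\lambda_j$ by $\bar\lambda_j$, keeping the case distinction of the given type. This extends the left side of (6.4) to a $C^3$ function on a full neighborhood. The extension agrees with it at points of this type.

Let $n\geq 2$ be the largest $|\nu|$ with $c_\nu\ne0$ at the given point. Set
$$P(x)=\sum_{|\nu|=n}\frac{c_\nu}{\nu!}\prod_j(\zeta_j^\sigma(x))^{\nu_j}.$$
The exponents $\kappa\cdot\nu$ in this sum are distinct. If $n\ge3$, then $\nu_{m+1}=0$ and this follows from Lemma 6.4. If $n=2$, the numbers $\kappa_i+\kappa_j$ and $\kappa_i^2+\kappa_j^2=2\omega-r$ determine the pair $\{i,j\}$.

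By (6.3), one term of $P$ therefore dominates at infinity. Its angular factor is a product of nonzero analytic functions, so it is not identically zero. After multiplying the left side of (6.4) by $i$ if necessary, $\operatorname{Re}P\ne0$ on the far part of an open cone.

Since $\mathcal D(r)$ has infinite rank, we can choose more than $\dim w$ real valued $h_i\in C_c^\infty$ with $\mathcal D(r)^Th_i$ linearly independent. Put
$$\mathcal F_i=\operatorname{Re}\Big\langle h_i,\mathcal D(r)\sum_\nu c_\nu G_\nu(\zeta)\Big\rangle.$$
For $\mathbf b\ne0$, the function $\psi=\mathcal D(r)^T\sum b_ih_i$ is a nonzero real valued solution of $H^T\psi=r\psi$.

By (4.2), the only term of $\sum c_\nu G_\nu$ containing $\beta^{(n)}$ is $\beta^{(n)}(\phi^2)\phi^{n+1}P\,(1,-1)$, and no higher derivative of $\beta$ occurs. So $\mathbf b\cdot\mathcal F$ satisfies (6.1) with
$$\Gamma_n=\phi^{n+1}(\operatorname{Re}P)(\psi_1-\psi_2).$$
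By (6.2), applied to $\sigma_3\psi$, this is nonzero on an unbounded set. Lemmas 6.2 and 6.1(b) show that the solutions of (6.4) form a thin set.

Take the union over $M$, the charts, the types, $\mathsf F$ and the finitely many resonant frequencies. Outside a meagre set of $\mathfrak p$, every ground state satisfying (H3)–(H4) also satisfies (H5)–(H6). Theorem 2.2 now gives Theorem 2.1 for $\mathcal V_\infty$.

It remains to treat the Schwartz space. In each chart the bad points lie in sets of two kinds:

- the set where $I+R_0^+(\tau)W$ has a kernel for some $\tau>\omega$;
- for a fixed type and a fixed $\mathsf F$, the set where $\mathsf F$ is admissible, $\mathcal D(r)$ is defined, and (6.4) has a solution.

The number of eigenvalues in $(0,\omega)$, counted with multiplicity, is lower semicontinuous, and $\dim\mathcal K$ is upper semicontinuous. So the points of a given type form an $F_\sigma$ set. The other conditions are open or closed, and the additional variables are finite dimensional. Hence the projections of these sets to $\mathcal P$ are $F_\sigma$.

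We have shown that these projections are meagre when $V$ is restricted to $\mathcal V_\infty$. Since $\mathcal V_\infty$ is densely and continuously embedded in the Schwartz space, their closed pieces have empty interior. So they are meagre in the Schwartz topology as well. ∎
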